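\documentclass[aps,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand\E{\mathbb E}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\begin{document}

\title{\Large Haldane's exponent as an upper bound on the gap of large-spin antiferromagnetic chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The non-linear sigma model predicts that the spin-$S$ Heisenberg chain with dimerisation $\delta$ reaches strong coupling at the length $\exp(\pi S\sqrt{1-\delta^2})$. We prove one side of this prediction, with its exact exponent, from the lattice Hamiltonian. As $S\to\infty$, a) the gap is at most $\exp[-(1-o(1))\pi S\sqrt{1-\delta^2}]$, and b) N\'eel correlations remain of order $S^2$ up to every length with a smaller exponent. The proof extends infra-red bounds to non-linear block spins, and obtains the one-loop flow of the coupling as an inequality. We close with the questions that remain open.
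\end{abstract}
\maketitle

\section{I. Introduction}

The dimerised Heisenberg antiferromagnet of spin $S$ on a ring of even length $L$ is
\begin{equation}
H=\sum_x J_x\,{\bf S}_x\cdot{\bf S}_{x+1},\qquad J_x=1+(-1)^x\delta,\qquad |\delta|<1 .
\end{equation}
This is the $J_2=0$ line of the $J_1$-$J_2$-$\delta$ model reviewed by Rao \cite{rao}. Its ground state is a unique singlet obeying the Marshall sign rule \cite{lm}. Let $\Delta_L$ be the excitation energy of the lowest triplet, and put $\Delta=\limsup_{L\to\infty}\Delta_L$. We write $\omega$ for any limit point of the ground states as $L\to\infty$, and $v=\sqrt{1-\delta^2}$.

How small is $\Delta$ at large $S$? Earlier work is of three kinds.

\begin{itemize}
\item Field theory. The chain is mapped approximately to the $O(3)$ sigma model with bare coupling $g_0^2=2/(vS)$ \cite{haldane,affleck}. The one-loop flow \cite{polyakov},
\begin{equation}\label{rg}
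g_0^2/g^2(\ell)=1-\frac{\ln\ell}{\pi vS},
\end{equation}
suggests $\Delta\sim e^{-\pi vS}$, except at gapless points. At $\delta=0$, Schwinger boson mean field theory gives the same exponent \cite{aa}. Neither derivation controls its errors.

\item Numerical methods. The gaps computed at $\delta=0$ for integer $S\le6$ agree well with Haldane's form $S^2e^{-\pi S}$ \cite{nakano}.

\item Rigorous results. At $\delta=0$, a unique gapped ground state is impossible for half-odd-integer spin \cite{lsm}. For $S=1$ a gap was recently established with computer assistance \cite{oai}, and that method has since been extended \cite{ext}. Mass generation has also been established for classical $O(n)$ models, with exact asymptotics for $n=4$ \cite{oaion}. These works do not address the quantum chain as $S\to\infty$. The closest tool is the infra-red bound \cite{dls,kls}. Inserted in the sum rule for ${\bf S}_x^2$, the bound of Ref.~\cite{kls} reaches only the length $e^{\pi S/\sqrt6}$ at $\delta=0$. We know of no published proof of a larger exponent.
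\end{itemize}

Here we reach the full exponent of Eq.~(\ref{rg}).

\medskip\noindent{\bf Theorem.} {\it Fix $|\delta|<1$ and $0<\tau<1$. There are $c>0$ and $S_0$ such that for all spins $S\ge S_0$, integer or not, and every $\omega$,

a) $\Delta\le e^{-\tau\pi vS}$;

b) $(-1)^{x-y}\,\omega({\bf S}_x\cdot{\bf S}_y)\ge cS^2$ whenever $|x-y|\le e^{\tau\pi vS}$.}
\medskip

The idea is to average the N\'eel field over a block, normalise the result, and repeat. In Sec.~II we bound the fluctuations of such composite fields by their gradients. This requires some care, since the spins do not commute and their path integral has a complex weight. In Sec.~III we show that the gradients grow no faster than Eq.~(\ref{rg}) allows.

Reflection positivity is taken from Ref.~\cite{dls}, and its combination with a double commutator from Ref.~\cite{kls}. Normalised block spins are familiar from classical models \cite{st}. The recursion in Sec.~III was guided by the Ricci flow picture of renormalisation \cite{friedan} and by gradient estimates for heat flows \cite{heat}.

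\section{II. Bounds on composite fields}

\subsection{1. Polynomials in space and in time}

Put $n_x=(-1)^x{\bf S}_x/S$ and $K_x=SJ_x$, so that $H/S=-\sum_xK_x\,n_x\cdot n_{x+1}$. In the GNS space of $\omega$, let $\Omega$ be the ground state vector and $h\ge0$ the Hamiltonian corresponding to $H/S$, with $h\Omega=0$. Let $D=e^{iq}$ be translation by two sites.

Constants $C$ may depend on $\delta$ and on the degrees of polynomials, but never on $S$. Limits refer to $S\to\infty$, with $\omega$ chosen arbitrarily for each $S$. The symbol $\approx$ means equality up to $o(1)$ in norm.

The N\'eel state has energy $-S^2$ per site, and $2\,{\bf S}_x\cdot{\bf S}_{x+1}=({\bf S}_x+{\bf S}_{x+1})^2-2S(S+1)$. Hence
\begin{equation}\label{local}
\|(n^a_x-n^a_{x+1})\Omega\|^2\le C/S .
\end{equation}

Let $p$ be a real polynomial in finitely many vectors $y_i\in\mathbb R^3$, $i\in\mathbb Z$. Let $\|p\|$ be the sum of the moduli of its coefficients, and $a_i(p)$ the same sum over the monomials involving $y_i$. Define
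\[
I(p)=\sum_i a_i(p)^2 .
\]
We shall read the index $i$ in two ways.

\begin{itemize}
\item As a position. The Hermitian operator $Q(p)$ is obtained by substituting $n_{2i}$ for $y_i$ and symmetrising each monomial. Measuring the even spins of $\omega$ in coherent states gives a shift-invariant probability law for unit vectors $y_i$, with expectation $\E$. The standard semiclassical estimates \cite{coh} are
\begin{equation}\label{semi}
\|Q(p)\|\le\|p\|,\qquad \|Q(p)Q(p')-Q(pp')\|\le \frac{C\|p\|\|p'\|}{S},\qquad |\omega(Q(p))-\E p|\le \frac{C\|p\|}{S}.
\end{equation}

\item As an imaginary time. We write $p[x]$ for the result of substituting $\int_i^{i+1}n_x(t)\,dt$ for $y_i$. It is used inside time-ordered expectations, which for $t_1<\dots<t_d$ are
\[
\la n(t_1)\cdots n(t_d)\ra=\la\Omega,n\,e^{-(t_2-t_1)h}n\cdots e^{-(t_d-t_{d-1})h}n\,\Omega\ra .
\]
These are limits of the same quantities on rings. Indeed, real-time correlations converge, and for $h\ge0$ the operator $e^{-th}$ is a Poisson integral of $e^{ish}$.

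For $p$ in the variables $y_0,\dots,y_{\ell-1}$, define the operator $T(p)$ by replacing each ordered product in $p[0]$ by
\[
e^{-t_1h}n\,e^{-(t_2-t_1)h}n\cdots n\,e^{-(\ell-t_d)h}.
\]
Then $\|T(p)\|\le\|p\|$. Placing two time windows end to end multiplies the operators, and reversing the order of the variables gives the adjoint.
\end{itemize}

\subsection{2. An infra-red bound for polynomials}

With $\alpha$ running over multi-indices, define the quadratic forms
\[
B_x(U)=\sum_{\alpha\ne0}\frac{K_x^{-|\alpha|}}{\alpha!}\,\big\la(\partial^\alpha U)[x]\,(\partial^\alpha U)[x+1]\big\ra,\qquad B=\tfrac12(B_0+B_1).
\]
The sum of $\|\partial^\alpha U\|$ over those $\alpha$ which involve $y_i$ is at most $Ca_i(U)$. Therefore
\begin{equation}\label{B}
B(U)=\sum_\pm\frac1{2S(1\pm\delta)}\sum_i\big\la(\nabla_iU)[0]\cdot(\nabla_iU)[\pm1]\big\ra+O\big(I(U)/S^2\big),
\end{equation}
and $|B(U)|\le CI(U)/S$.

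\medskip\noindent{\bf Lemma 1.} {\it For real polynomials $U,V$ there is a complex measure $\mu$ on $[-1,1]$ such that, for all $j\in\mathbb Z$,}
\[
\tfrac12\big\la U[0]V[2j]+V[0]U[2j]\big\ra=\int z^{|j|}d\mu(z),\qquad \int(1-z)\,d|\mu|\le\tfrac12\big(B(U)+B(V)\big).
\]

{\it Proof.} By polarisation we may take $V=U$. We begin on the ring, at inverse temperature $\beta$. Reflection combined with time reversal gives an antilinear algebra isomorphism $\theta$ from the sites $1,\dots,L/2$ to the other half. It satisfies $\theta n_x=n_{1-x}$ and ${\rm Tr}[\theta(X)Y]=\overline{{\rm tr}X}\;{\rm tr}Y$.

Take real vector sources $f(t)$ and $g_x(t)$, $x\ge1$, constant on unit time intervals, and a second such set $f',g'$. Consider the kernel
\[
e^{\int f\cdot f'dt/K_0}\Big\la\exp\int\Big(f\cdot n_1+f'\cdot n_0+\sum_{x\ge1}(g_x\cdot n_{1-x}+g'_x\cdot n_x)\Big)dt\Big\ra_{\beta,L}.
\]
In the time-ordered exponent, the terms containing $f,f'$ combine with the bond $(0,1)$ into
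\[
K_0\,\theta(n_1+f/K_0)\cdot(n_1+f'/K_0).
\]
The opposite bond is $K_{L/2}\,\theta(n_{L/2})\cdot n_{L/2}$. The remaining terms have the form $\theta(R_g)+R_{g'}$. The Dyson expansion in the two crossing bonds writes the kernel as a positive superposition of products $\overline{Z(f,g)}Z(f',g')$. It is thus positive semidefinite.

Apply the operators $U(\partial/\partial f)$, labelled $x=0$, and $U(\partial/\partial g_x)$, labelled $x\ge1$, at zero source. Do the same for the primed sources, and let $\beta\to\infty$ and then $L\to\infty$. By the Leibniz rule,
\begin{equation}\label{gram}
(e_x,e_y)=\la U[1-x]\,U[y]\ra+\delta_{x0}\delta_{y0}B_0(U),\qquad x,y\ge0,
\end{equation}
is the Gram matrix of some vectors $e_x$.

The shift $Pe_x=e_{x+2}$ is symmetric for this form, whose entries are bounded. Iterating $\|P\psi\|^2\le\|\psi\|\|P^2\psi\|$ shows that $P$ is a self-adjoint contraction. Since $\la U[0]U[2j]\ra=(e_1,P^{|j|}e_0)$, we take for $\mu$ the spectral measure of $P$ between $e_1$ and $e_0$. Writing $c_{xy}=\la U[x]U[y]\ra$, we get
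\[
2\int(1-z)\,d|\mu|\le(e_0,(1-P)e_0)+(e_1,(1-P)e_1)=B_0+2c_{01}-c_{12}-c_{03}.
\]
Reflection in the bond $(1,2)$ similarly gives vectors $e'_x$, $x\ge1$, and
\[
0\le\|e_1'-e_3'\|^2=B_1+c_{12}-2c_{01}+c_{03}.
\]
Adding the two inequalities completes the proof. $\Box$

\medskip
Choosing $V=p$ and $U$ its mirror image in time, and using $|1-z^{|j|}|\le|j|(1-z)$, we obtain
\begin{equation}\label{reg}
\|(D^j-1)T(p)\Omega\|^2\le C|j|\,I(p)/S .
\end{equation}

\subsection{3. A sum rule for polynomials}

\noindent{\bf Lemma 2.} {\it The operator $Q=Q(p)$ satisfies $\|[Q,[H,Q]]\|\le CI(p)$ and
\begin{equation}\label{fsum}
\|h^{1/2}Q\Omega\|^2\le\frac1S\sum_i\E|\nabla_ip|^2+\frac{CI(p)}{S^{3/2}} .
\end{equation}
If $\|p\|$ stays bounded and $tI(p)/S\to0$, then $\|[Q,e^{-th}]\|\to0$.}
\medskip

{\it Proof.} Write $H=-S^2\sum_in_{2i}\cdot w_i$, where $w_i=(1+\delta)n_{2i+1}+(1-\delta)n_{2i-1}$ commutes with $Q$. Then
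\[
[Q,[H,Q]]=S^2\sum_{i,a}[Q,[Q,n_{2i}^a]]\,w_i^a .
\]
Expand both copies of $Q$ in monomials. A term vanishes unless the inner monomial involves $y_i$ and shares a site with the outer one. The surviving terms have total weight at most $CI(p)$, and each commutator gives a factor $1/S$. This proves the norm bound.

Let $\{y_i^a,y_i^b\}=\epsilon^{abc}y_i^c$. Reordering factors replaces $S^2[Q,[Q,n_{2i}^a]]$ by $-Q(\{p,\{p,y_i^a\}\})$, with total error $CI(p)/S$. By Eq.~(\ref{local}), we may replace $w_i\Omega$ by $2n_{2i}\Omega$, with total error $CI(p)/\sqrt S$. Up to these errors, Eq.~(\ref{semi}) gives
\[
\omega([Q,[H,Q]])=-2\sum_i\E\,y_i\cdot\{p,\{p,y_i\}\}=2\sum_i\E|y_i\times\nabla_ip|^2 ,
\]
where we used $\{p,|y_i|^2\}=0$. The left side equals $2S\|h^{1/2}Q\Omega\|^2$, which proves Eq.~(\ref{fsum}).

The last claim uses the argument of Glaeser's inequality \cite{glaeser}. Let $\eta=CI(p)/S$ bound $\|[Q,[Q,h]]\|$. Expanding $e^{\pm isQ}he^{\mp isQ}\ge0$ to second order gives $\pm i[Q,h]\le h/s+s\eta/2$ for $s>0$. For $s=\sqrt{2/(\eta t)}$ the right side is $\sqrt{\eta/(2t)}\,(1+th)$. So $R=(1+th)^{-1}$ obeys
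\[
\|[Q,R]\|=t\|R[Q,h]R\|\le\sqrt{\eta t/2}\to0 .
\]
Finally, $e^{-th}$ is a fixed continuous function of $R\in[0,1]$, and can be approximated uniformly by polynomials in $R$. $\Box$

\subsection{4. Equivalence of space and time averages}

Lemma 1 concerns polynomials in time, and Lemma 2 polynomials in space. We now show that the two readings agree for block spins.

Fix $\varepsilon>0$ and put
\[
M=\lceil e^{\varepsilon\pi vS}\rceil,\qquad \ell_k=M^k .
\]
A {\it field of level} $0$ is a polynomial in $y_0$. For a field $A$ of level $k$, let $A^{(b)}$ be $A$ with its variables shifted by $b\ell_k$, and let
\[
\bar A=\frac1M\sum_{b=0}^{M-1}A^{(b)} .
\]
A field of level $k+1$ is a polynomial in finitely many such averages. All polynomials in this recursive definition are real and independent of $S$. Constants may now depend on them and on $\varepsilon$.

By induction, a field $A$ of level $k$ depends on $y_0,\dots,y_{\ell_k-1}$, has bounded degree, and satisfies
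\[
\|A\|\le C,\qquad a_i(A)\le C/\ell_k,\qquad I(A)\le C/\ell_k .
\]
It is invariant under reversal of its variables, so $T(A)$ is self-adjoint. By Lemma 2,
\begin{equation}\label{comm}
[Q(A),e^{-th}]\approx0\quad\hbox{uniformly for }0\le t\le\ell_k .
\end{equation}
Also $[Q(A),n_x^a]\approx0$. Hence $[Q(A),T(A')]\approx0$ for any field $A'$ of level at most $k$.

Because Eq.~(\ref{B}) involves two sites, we also need {\it split fields}. They are built in the same way from pairs $(y_i,y_i')$. In $T$ we read $y$ at site $0$ and $y'$ at a fixed neighbour $\pm1$, while in $Q$ we set $y'=y$. The preceding statements apply to them too.

\medskip\noindent{\bf Lemma 3.} {\it Let $A$ have level $k$. Then

(i) $T(A)\Omega\approx Q(A)\Omega$, also if $A$ is split;

(ii) $e^{-sh}Q(A)\Omega\approx Q(\bar A)\Omega$, uniformly for $\ell_{k+1}/\sqrt S\le s\le\ell_{k+1}$.}
\medskip

{\it Proof.} For (i) at level $0$, take an ordered product acting on $\Omega$. Its last spin may be placed at site $0$ by Eq.~(\ref{local}), and then moved to the far left by Eq.~(\ref{comm}). Repeat with the remaining spins.

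Next we deduce (ii) from (i). Put $m=\lfloor M/\sqrt S\rfloor$ and $\Pi=m^{-1}\sum_{b<m}e^{-b\ell_kh}$. Then $\Pi T(A)\Omega=T(p)\Omega$, where $p=m^{-1}\sum_{b<m}A^{(b)}$ has $I(p)\le C/(m\ell_k)$. By Eq.~(\ref{reg}), any $D^j$ with $|j|\le\ell_{k+1}$ changes this vector by $O(S^{-1/4})$. Averaging over $j=b\ell_k$, $0\le b<M$, and using (i), we find
\[
\Pi\,(Q(A)-Q(\bar A))\Omega\approx0 .
\]
As functions of $h$, $0\le e^{-sh}\le\Pi$. So we may replace $\Pi$ by $e^{-sh}$, and Eq.~(\ref{comm}) gives (ii).

Finally we prove (i) at level $k+1$. It suffices to treat a product $\bar A_1\cdots\bar A_d$, which is an average over $d$ block labels. Except for a fraction $O(S^{-1/2})$ of the terms, these labels and their differences exceed $M/\sqrt S+1$. After relabelling, each such term gives a vector
\[
e^{-s_1h}T(A_1)\cdots e^{-s_dh}T(A_d)\Omega ,
\]
with all the times in the range of (ii). By (i) and (ii) at level $k$, we may replace $e^{-s_dh}T(A_d)\Omega$ by $Q(\bar A_d)\Omega$. Move $Q(\bar A_d)$ to the far left and repeat. By Eq.~(\ref{semi}) the result is $\approx Q(\bar A_1\cdots\bar A_d)\Omega$. $\Box$

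\medskip
If $Z$ has level $k+1$, then (ii) and Eq.~(\ref{comm}) imply, uniformly for $0\le t\le\ell_{k+1}$,
\begin{equation}\label{cond}
\E[ZA]\approx\la Q(Z)\Omega,e^{-th}Q(A)\Omega\ra\approx\E[Z\bar A].
\end{equation}

\subsection{5. Fluctuations between two scales}

For fields of level $k$, define $G(A,A')=\ell_k\sum_i\nabla_iA\cdot\nabla_iA'$. It obeys the chain rule, and $G(\bar A,\bar A')=\overline{G(A,A')}$. So it is again a field of level $k$. If $\nabla_iA'$ is evaluated at $y'$ instead of $y$, we get a split field.

The central estimate bounds the variance of a field within a block, even after weighting by any function of the coarser fields.

\medskip\noindent{\bf Lemma 4.} {\it Let $A$ have level $k$, let $W$ have level $k+1$, and put $G=G(A,A)$. Then}
\begin{equation}\label{key}
\E\big[W^2(\overline{A^2}-\bar A^2)\big]\le\varepsilon\,\E[W^2\bar G]+o(1).
\end{equation}

{\it Proof.} Write $\ell=\ell_k$, $\ell'=\ell_{k+1}$ and $\gamma=\E[W^2\bar G]$. Let
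\[
\xi=Q(AW)\Omega,\qquad \Phi=T(W)\Omega,\qquad \xi'=T(A)\Phi .
\]
Lemma 3 and $[Q(W),T(A)]\approx0$ give $\xi\approx\xi'$. Let $\sigma$ and $\sigma'$ be their joint spectral measures for the momentum $q\in(-\pi,\pi]$ and the energy $\lambda$ of $h$. These differ by $o(1)$ in total variation.

Choose a smooth, real, even function $\chi$, supported in $1\le|q|\le2$, with $\int_0^\infty\chi^2dq/q=1$. We first study the momentum shell $\chi_r(q)=\chi(rq)$, for
\begin{equation}\label{range}
\sqrt S\,\ell\le r\le\ell'/\sqrt S .
\end{equation}
All estimates are uniform in this range.

\medskip{\it Step 1: the first moment of the energy.} For a finitely supported real sequence $\varphi$, let $p_\varphi$ be the sum over $j$ of $\varphi_j$ times the shift of $AW$ by $j$. Young's inequality gives $I(p_\varphi)\le C\|\varphi\|_2^2$. So Lemma 2 yields
\begin{equation}\label{crude}
\int|\hat\varphi(q)|^2\lambda\,d\sigma=\|h^{1/2}Q(p_\varphi)\Omega\|^2\le C\|\varphi\|_2^2/S .
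\end{equation}
For the sharp constant, separate the derivatives falling on $A$ from those falling on $W$. At most $\ell$ shifts of $A$ involve a given $y_i$. The Cauchy-Schwarz inequality for the first part and the triangle inequality for the second give
\[
\Big(\sum_i\E|\nabla_ip_\varphi|^2\Big)^{1/2}\le(\E[W^2G])^{1/2}\|\varphi\|_2+C\|\varphi\|_1/\sqrt{\ell'} .
\]
Insert this in Eq.~(\ref{fsum}). The resulting bound extends to summable $\varphi$ by Fatou's lemma. Take $\hat\varphi=\chi_r|q|^{-1/2}$, for which $\|\varphi\|_2^2=1/\pi$ and $\|\varphi\|_1\le C\sqrt r$. With Eq.~(\ref{cond}), we obtain
\begin{equation}\label{plus}
\int\chi_r^2\,\frac{\lambda}{|q|}\,d\sigma\le\frac{\gamma+o(1)}{\pi S}.
\end{equation}

\medskip{\it Step 2: the inverse moment.} Put
\[
m=\lceil(r\ln S)/\ell\rceil,\qquad s=m\ell,\qquad \eta_r=\ell/s+s/\ell'+\sqrt{r/\ell'} .
\]
The polynomial $m^{-1}\sum_{b<m}A^{(b)}$ occupies the time window $[0,s]$. Let $U$ be its product with a copy of $W$ on $[-\ell',0]$, and $V$ its product with a copy of $W$ on $[s,s+\ell']$.

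Consider the sum over $i$ in Eq.~(\ref{B}) for $U$. Derivatives of $W$ contribute $O(1/\ell')=o(1/s)$. The other derivatives contribute
\[
\frac1{sm}\sum_{b<m}\la T(\widetilde W)\Omega,e^{-b\ell h}T(\widetilde G)\Omega\ra ,
\]
where $\widetilde W=W(y)W(y')$ and $\widetilde G$ is the split version of $G$. By Lemma 3 and Eq.~(\ref{cond}), this is $(\gamma+o(1))/s$. The same argument applies to $V$, so
\begin{equation}\label{BUV}
B(U),\ B(V)=\frac{\gamma+o(1)}{v^2Ss}.
\end{equation}

We now express $\la U[0]V[2j]\ra$ through $\sigma'$. Shifting $W$ by $\ell$ changes it by $O(1/M)$ in norm. Together with Eq.~(\ref{reg}), this shows that
\begin{equation}\label{slow}
\|(e^{-b\ell h}-1)\Phi\|\le Cs/\ell'\quad(0\le b\le m),\qquad \|(D^j-1)\Phi\|\le C\sqrt{|j|/\ell'} .
\end{equation}
Expand in the block label $b$ at site $0$ and the label $b'$ at site $2j$. The terms with $b=b'$ total $O(1/m)$. A term with $b<b'$ is $m^{-2}$ times
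\[
\big\la T(A)e^{-b\ell h}\Phi,\;e^{-(b'-b-1)\ell h}D^j\,T(A)e^{-(m-1-b')\ell h}\Phi\big\ra .
\]
For $b>b'$ the operators $T(A)$ and $D^jT(A)D^{-j}$ occur in the other order, between the same end vectors $\Phi$ and $D^j\Phi$. By Eq.~(\ref{slow}), we may drop the outer exponentials in both cases, and interchange the end vectors in the second. Hence
\begin{equation}\label{corr}
\la U[0]V[2j]\ra=\int\cos(qj)\,\kappa(\lambda)\,d\sigma'+O\big(\eta_r(1+|j|/r)\big),\qquad
\kappa=\frac2{m^2}\sum_{b<b'}e^{-(b'-b-1)\ell\lambda}.
\end{equation}
Comparing with the average of $e^{-\lambda|t-t'|}$ over $[0,s]^2$, we have
\begin{equation}\label{kappa}
\kappa+\frac1m\ge\frac{2(s\lambda-1+e^{-s\lambda})}{(s\lambda)^2}\ge\frac2{s\lambda+2}.
\end{equation}
The last inequality is equivalent to $\tanh(s\lambda/2)\le s\lambda/2$.

Write $\psi(q)=|q|\chi_r^2=\sum_j\psi_j\cos qj$. By smoothness, $\sum_j|\psi_j|(1+|j|/r)\le C/r$. For $|z|<1$,
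\[
0\le\sum_j\psi_jz^{|j|}=\int\frac{dq}{2\pi}\,\frac{\psi(q)(1-z^2)}{1-2z\cos q+z^2}
\le(1-z)\int\frac{dq}{2\pi}\,\frac{2\psi(q)}{\sin^2q}=(1-z)\,\frac{2+o(1)}\pi ,
\]
and the bound extends to $z=\pm1$ by continuity. Sum Eq.~(\ref{corr}) against the even sequence $\psi_j$, and bound the left side by Lemma 1 and Eq.~(\ref{BUV}). Using Eq.~(\ref{kappa}) and multiplying by $s/2$, we get
\begin{equation}\label{minus}
\int\chi_r^2\,\frac{|q|}{\lambda+2/s}\,d\sigma'\le\frac{\gamma+o(1)}{\pi v^2S}+C\eta_r\ln S .
\end{equation}

\medskip{\it Step 3: the sum over shells.} Let $\vartheta=(\lambda+2/s)/(v|q|)$. The Cauchy-Schwarz inequality and Eqs.~(\ref{plus}) and (\ref{minus}) give
\[
|\la\xi,\chi_r^2\xi'\ra|\le\frac12\int\chi_r^2\vartheta\,d\sigma+\frac12\int\frac{\chi_r^2}{\vartheta}\,d\sigma'
\le\frac{\gamma+o(1)}{\pi vS}+\frac C{\ln S}\int\chi_r^2\,d\sigma+C\eta_r\ln S .
\]
Integrate with $dr/r$ over the range (\ref{range}), whose logarithmic length is at most $\varepsilon\pi vS$. The function $f=\int\chi_r^2\,dr/r$ lies in $[0,1]$, and $\int\eta_r\,dr/r=O(S^{-1/4})$. Since $\xi\approx\xi'$,
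\begin{equation}\label{f}
\int f\,d\sigma\le\varepsilon\gamma+o(1).
\end{equation}

By Lemma 3 and Eqs.~(\ref{comm}) and (\ref{cond}), the left side of Eq.~(\ref{key}) is, up to $o(1)$,
\[
\|\xi\|^2-\|e^{-\ell'h}\xi\|^2=\int(1-e^{-2\ell'\lambda})\,d\sigma .
\]
We have $f=1$ for $2\sqrt S/\ell'\le|q|\le1/(\sqrt S\ell)$, so Eq.~(\ref{f}) covers these momenta.

For larger momenta, Eq.~(\ref{reg}) gives $\int(1-\cos qj)\,d\sigma'\le C|j|/(S\ell)$. Averaging over $|j|\le\lceil4\sqrt S\ell\rceil$ shows that they carry $\sigma'$-measure $O(S^{-1/2})$, and hence $\sigma$-measure $o(1)$.

For smaller momenta, use $1-e^{-2\ell'\lambda}\le2\ell'\lambda$. Apply Eq.~(\ref{crude}) to the uniform distribution $\varphi$ on $\lfloor\ell'/(2\sqrt S)\rfloor$ consecutive integers, for which $|\hat\varphi|\ge1/2$ at these momenta. Their contribution is $O(S^{-1/2})$. $\Box$

\medskip
For bounded random variables or symmetric matrices, write $X\lesssim Y$ if the negative part of $Y-X$ tends to zero in probability. By shift invariance, such relations survive block averaging.

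The quantity $Z=\varepsilon\bar G-(\overline{A^2}-\bar A^2)$ is a bounded field of level $k+1$. In Lemma 4, let $W$ run through polynomials in $Z$ that approximate its negative part $Z_-$ uniformly. This gives $\E Z_-^3\to0$, that is,
\begin{equation}\label{poincare}
\overline{A^2}-\bar A^2\lesssim\varepsilon\,\overline{G(A,A)} .
\end{equation}

\section{III. The dimerised chain at large spin}

\subsection{1. The running coupling}

Given $\tau<1$, take a large integer $N$, independent of $S$, and set $\varepsilon=\tau/N$. Then $\ell_N\ge e^{\tau\pi vS}$.

Let $F(X)=\phi(|X|^2)X$, with $\phi$ smooth and $F(X)=X/|X|$ for $|X|\ge1/2$. Define the block spins
\[
u_0=y_0,\qquad u_{k+1}=F(\bar u_k),
\]
and the $3\times3$ matrices $G_k^{ab}=G(u_k^a,u_k^b)$ and $\Sigma_k=\overline{u_ku_k^T}-\bar u_k\bar u_k^T\ge0$. The chain rule gives
\begin{equation}\label{chain}
G_0=1,\qquad G_{k+1}=F'(\bar u_k)\,\bar G_k\,F'(\bar u_k)^T .
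\end{equation}

If $\phi$ is replaced by a polynomial, all of these become fields. Approximate $\phi$ by polynomials in $C^1$ on a large interval. For $k\le N$, the approximations of $u_k$ and $G_k$ then converge uniformly in $S$ and in the unit vectors $y_i$. So Eq.~(\ref{poincare}) holds for every component of $u_k$ along a fixed direction. A finite net of directions gives
\begin{equation}\label{Sigma}
\Sigma_k\lesssim\varepsilon\bar G_k .
\end{equation}

Define numbers $\rho_k$ by
\begin{equation}\label{flow}
\rho_1=1-3\varepsilon,\qquad \rho_{k+1}=\rho_k-\varepsilon-5\varepsilon^2/\rho_k .
\end{equation}
For large $N$, induction gives $\rho_k\ge1-k\varepsilon-2\varepsilon-10\varepsilon/(1-\tau)\ge(1-\tau)/2$ for all $k\le N$. We may also assume $\varepsilon/\rho_k\le1/10$. We claim that, for $1\le k\le N$,
\begin{equation}\label{claim}
|u_k|\to1\ \hbox{in probability},\qquad G_k\lesssim(1-u_ku_k^T)/\rho_k .
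\end{equation}

For $|X|\ge1/2$, the matrix $F'(X)$ is $|X|^{-1}$ times the projection orthogonal to $X$. The case $k=1$ therefore follows from $1-|\bar u_0|^2={\rm tr}\,\Sigma_0\lesssim3\varepsilon$.

Assume the claim at level $k$, and put $X=\bar u_k$, $\Sigma=\Sigma_k$ and $z=\varepsilon/\rho_k$. Block averaging and Eq.~(\ref{Sigma}) give
\[
\rho_k\bar G_k\lesssim1-XX^T-\Sigma,\qquad \Sigma\lesssim z\,(1-XX^T-\Sigma),
\]
while $|X|^2+{\rm tr}\,\Sigma\to1$ in probability. Taking the trace, $1-|X|^2\lesssim2z$, and so $|u_{k+1}|\to1$.

In any orthonormal frame whose third axis is along $X$,
\[
\Sigma^{22}\lesssim z,\qquad \Sigma^{33}\lesssim z(1-|X|^2)\lesssim2z^2 .
\]
Then Eq.~(\ref{chain}) gives, uniformly in the frame,
\[
\rho_kG_{k+1}^{11}\lesssim\frac{1-\Sigma^{11}}{|X|^2}\lesssim1+\frac{\Sigma^{22}+\Sigma^{33}}{|X|^2}
\lesssim1+\frac{z+2z^2}{1-2z}\le1+z+5z^2\le\frac{\rho_k}{\rho_{k+1}} .
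\]
The first axis is an arbitrary direction orthogonal to $X$, and $G_{k+1}X=0$ when $|X|\ge1/2$. This proves Eq.~(\ref{claim}).

Both transverse modes shorten the block spin, but one of them cancels in the last display. This cancellation produces the $O(3)$ coefficient of the $\beta$-function: as $\varepsilon\to0$, Eq.~(\ref{flow}) becomes Eq.~(\ref{rg}), with $\rho_k$ in the role of $g_0^2/g^2(\ell_k)$.

\subsection{2. The gap}

Fix a polynomial approximation of $\phi$ so accurate that the resulting level-$N$ field $u$ has $\E|u|^2\ge1/2$ for large $S$. Since $u$ is rotation covariant, $Q(u)$ is a vector operator. It therefore maps the singlet ground state of a ring into the triplet sector.

Choose $\omega$ as a limit along lengths for which $\Delta_L\to\Delta$. The variational principle, Eq.~(\ref{semi}) and Lemma 2 give
\[
\Delta\le\frac{\sum_a\omega([Q(u^a),[H,Q(u^a)]])}{2\sum_a\omega(Q(u^a)^2)}\le\frac C{\ell_N}\le Ce^{-\tau\pi vS}.
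\]
Running the argument with a slightly larger $\tau$ removes the constant. This proves part a).

\subsection{3. N\'eel correlations}

Now let $\omega$ be arbitrary, and let $u'$ be $u$ shifted by $2\ell_N$ variables. Lemma 3(i) and Eq.~(\ref{reg}) show that $Q(u')\Omega\approx Q(u)\Omega$. For large $S$, therefore,
\begin{equation}\label{uu}
\omega(Q(u)\cdot Q(u'))\ge1/3 .
\end{equation}

We pass to single spins using the valence bond rules \cite{vb}. On a ring, write each spin as a symmetrised product of $2S$ spins $1/2$. Consider the products $|V\ra$ of singlets directed from even to odd sites. Their sum lies in the spin-$S$ space and, by the Marshall rule, overlaps the ground state. Up to a constant, $-H$ is a positive sum of singlet projectors, each of which sends $|V\ra$ to a positive multiple of some $|V'\ra$. Also $\la V'|V\ra>0$ for all pairs. Applying $e^{-\beta H}$ to the sum, we see that $\omega$ is a limit of convex combinations of the functionals $\la V'|\cdot|V\ra/\la V'|V\ra$.

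Each functional is a product of rotation-invariant functionals over the loops formed by $V$ and $V'$. It has modulus at most one on products of Pauli matrices. For $x\ne y$, the mean of $n_x\cdot n_y$ is three times the probability that uniformly chosen constituents at $x$ and $y$ lie on one loop.

Expand $Q(u)\cdot Q(u')$, writing every spin factor as an average over constituents. For a fixed choice of sites and constituents, the term is a scalar product of two vector operators. It vanishes unless some loop meets both, because otherwise it factorises and each factor is zero by rotation invariance. The degree and norm of $u$ are bounded, so a union bound gives
\[
\omega(Q(u)\cdot Q(u'))\le C\max\omega(n_x\cdot n_y),
\]
with $x$ in the first block and $y$ in the second. By Eq.~(\ref{uu}), $\omega(n_0\cdot n_x)\ge1/(3C)$ for some even $x>2\ell_N$.

It remains to fill in the shorter distances, using the usual monotonicity that follows from reflection positivity (compare Ref.~\cite{lt}). Take $U=y_0^a$ in Eq.~(\ref{gram}). Then $\la U[0]U[4j+1]\ra=\|P^je_1\|^2$ is non-increasing in $j\ge0$. By Eq.~(\ref{comm}), it equals $\omega(n_0^an^a_{4j+1})+o(1)$, uniformly in $j$. By Eq.~(\ref{local}), moving either site by one step changes a correlation by $O(S^{-1/2})$. Hence $\omega(n_x\cdot n_y)\ge1/(3C)-o(1)$ for all $|x-y|\le\ell_N$. This proves part b).

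\section{IV. Conclusion}

We have shown that the large-spin Heisenberg chain, with or without dimerisation, keeps its N\'eel correlations up to the length predicted by the sigma model, to leading order in the exponent. Its gap obeys
\[
\limsup_{S\to\infty}\frac{\ln\Delta}{S}\le-\pi\sqrt{1-\delta^2}.
\]
No continuum limit or spin-wave expansion was assumed. If Haldane's formula is correct, the constant $\pi$ at $\delta=0$ cannot be improved.

The result is one-sided. It does not show that the gap is positive for large integer spin. That question depends on the Hopf term and on lengths beyond $e^{\pi vS}$, where our recursion ends. The proof also gives no rate for the correction to the exponent, and so does not reach the prefactor $S^2$. Finally, a frustrating coupling $J_2>0$ spoils the reflection positivity used in Lemma 1. The rest of the N\'eel region, and the spiral phase, will need a further idea.

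\end{document}
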